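# The Poisson–Dirichlet law for interacting random walk loop soups in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interacting random walk loop soups on boxes and tori of $\mathbb Z^d$, $d\ge3$, at high density, including the loop representation of the Spin $O(N)$ model. For every real $N>0$ we prove that macroscopic loops occur, that loops of intermediate length carry no mass, and that the normalised loop lengths converge to the Poisson–Dirichlet law $\mathrm{PD}(N/2)$. The local time of the short loops is bounded uniformly in the inverse temperature. The proof uses neither reflection positivity nor a spin representation.

## 1. Introduction

Let $d\ge3$, $\Lambda=\{0,\dots,L-1\}^d$ and $V=L^d$, with free or periodic boundary conditions. The *random walk loop soup* of [FQQT, QT] gives an ordered collection of rooted closed nearest-neighbour walks $\omega_1,\dots,\omega_k$ probability proportional to
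$$\frac1{k!}\Big(\frac N2\Big)^k\prod_{i=1}^k\frac{\beta^{|\omega_i|}}{|\omega_i|}\prod_{x\in\Lambda}U(n_x),$$
where $n_x$ is the total number of visits to $x$. It is equivalent to the random wire model of [BU]. The weight $U(n)=\Gamma(N/2)/(2^n\Gamma(n+N/2))$ gives the Spin $O(N)$ model. The weight $U(n)=e^{-u\binom n2}$ with $N=2$ gives a discrete version of the Bose gas.

### Previous results

*Existence of long loops.* Quitmann and Taggi [QT] proved that at large $\beta$ the loop through a given point has expected length of order $V$. They use reflection positivity, which requires an integer $N\ge2$ and an even torus. The recent work [KTW] on dimers and permutations uses the same method. For the spin systems themselves, long-range order can also be reached by expansions [FS, Bal].

Forien, Quattropani, Quitmann and Taggi [FQQT] asked for a general proof of the transition. They proposed to bound the local time of the microscopic loops uniformly in $\beta$, and obtained such a bound for each fixed loop length.

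*The law of the long loops.* Following [GUW], Benassi and Ueltschi [BU, §4.1] conjectured that the macroscopic loops occupy a deterministic fraction of the total length and divide it according to $\mathrm{PD}(N/2)$. For the XY weight they proved that the probability that distant points form an even partition agrees with this prediction.

Poisson–Dirichlet limits are known on the complete graph [Sch, BKLM], for models without spatial interaction between loops [BeU, EP], and for directed permutations on asymmetric tori [HH]. For the quantum Heisenberg ferromagnet, spontaneous magnetisation and the spherical law of the magnetisation were recently proved in [O1, O2]. To my knowledge, the law of the loop lengths was not known for any of the interacting soups above.

### New results

Let $\ell_1\ge\ell_2\ge\cdots$ be the loop lengths. Fix any $t_L\to\infty$ with $t_L/V\to0$, and put $\Sigma_L=\sum_i\ell_i\mathbf 1\{\ell_i>t_L\}$.

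**Theorem 1.** *Let $d\ge3$ and let $N>0$ be real. Assume one of the following.*

*(a) $c_1n^{-\tau}\le U(n)/U(n-1)\le c_2n^{-\tau}$ for all $n\geq1$, for some $\tau\ge1$ and $c_1,c_2>0$, and $\beta\ge\beta_0(d,N,U)$. This includes the Spin $O(N)$ weight.*

*(b) $U(n)=e^{-u\binom n2}$, $\beta\ge8\max(N,1/N)^{1/2}$ and $0<u\le u_0(d,N,\beta)$.*

*Then the following hold as $L\to\infty$.*

*(i) $P(\Sigma_L\ge cV)\to1$ for some $c>0$.*

*(ii) $\limsup V^{-1}E\sum_i\ell_i\mathbf 1\{\ell_i\le t_L\}\le C$, where $C$ is independent of $\beta$ in case (a) and of $u$ in case (b).*

*(iii) Changing the cutoff $t_L$ changes $\Sigma_L/V$ by $o(1)$ in probability.*

*(iv) $(\ell_i/\Sigma_L)_{i\ge1}$ converges in finite-dimensional distributions to $\mathrm{PD}(N/2)$, and is asymptotically independent of $\Sigma_L/V$.*

Part (ii) gives the uniform bound proposed in [FQQT], along any sequence of boxes on which the loop densities converge.

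**Corollary 2.** *For the XY weight ($N=2$) and all but countably many $\beta\ge\beta_0$, both $\Sigma_L/V$ and $\sum_i\ell_i/V$ converge in probability to positive constants. So the conjecture of [BU, §4.1] holds in full in this case.*

For other weights I do not prove that $\Sigma_L/V$ has a deterministic limit. I also do not treat $\beta$ near the critical point, or all the weights allowed in [QT].

### A general theorem

A *link configuration* is a finite set $\mathsf E$ of directed links between neighbours of the torus $\Lambda$, with $n_x$ in-links and $n_x$ out-links at each $x$. A link $e$ has tail $e^-$ and head $e^+$. A *wiring* $\pi$ consists of a bijection $\pi_x$ from in-links to out-links at each $x$. It is a permutation of $\mathsf E$, and its cycles are the *loops*. For $\theta>0$ let
$$\mathbb P(\pi)\propto\theta^{\#\text{loops}}.$$

In Sections 2–8, "edge" means a nearest-neighbour edge of the box, and distances are sup-norm distances on the torus. Call $x$ *regular* if $n_x\le\Gamma M$ and every edge at $x$ carries at least $M$ links, counting both directions. Then also $n_x\ge M$.

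**Theorem 3.** *For $d\ge3$, $\theta>0$, $\Gamma\ge1$ there are $M_0$ and $C$ with the following property. Let $M\ge M_0$. For each $L$ take a random link configuration such that, for all $S\subset\Lambda$ and $x\in\Lambda$,*
$$P(\text{no vertex of }S\text{ is regular})\le M^{-2|S|},\qquad E\,n_x^2\le(\Gamma M)^2.\tag{H}$$
*Given the links, sample $\pi$ from $\mathbb P$. Then (i)–(iv) hold with $c=M/3$, with this $C$, and with $\mathrm{PD}(\theta)$.*

**Method and credit.** The main estimate, Proposition 8, says that two sparse sets are joined by many strands, except with exponentially small probability. It forces every union of loops to be spread evenly over $\Lambda$. A switching argument then shows that the number of contacts between two arcs is proportional to the product of their lengths. This is the step assumed in the split–merge heuristic of [GUW, BU].

The use of pins, exposure of the unpinned loops, a random walk formula for the next pin, and sparse sets of obstacles also appears in [O1]. That argument treats loop weight two, using stable polynomials. Here the walk formula comes from the BEST bijection [AB], and an exploration that adds pins handles every $\theta$. The binary seeds below follow the renormalisation in [R]. The switching argument was suggested by the indistinguishability proof of [LS].

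**Conventions.** In Sections 2–8, the constants $c,C$ depend only on $d,\theta,\Gamma$. The parameter $M$ is large, and $L\to\infty$ after all other parameters are fixed. $\mathbb P$ is the law given the links and $P$ is the joint law. Put
$$\Delta=\lceil\Gamma M\rceil,\qquad\gamma=1/(4\Gamma).$$
By (H), $|\mathsf E|/V$ is bounded in $L^2$.

## 2. Blocks and seeds

Fix a large integer $b=b(d)$, put $D=b^{2d}$, and define $J$ by $b^J\le L<b^{J+1}$. For $1\le j\le J$ let $s_j=L/b^{J-j}$. The *$j$-intervals* are the level sets of $t\mapsto\lfloor t/s_j\rfloor$ on $\{0,\dots,L-1\}$. They have $\lfloor s_j\rfloor$ or $\lceil s_j\rceil$ points. The $0$-intervals are single points, and $s_0=1$.

A *$j$-block* is a product of $j$-intervals. The blocks form a tree with root $\Lambda$. For $j\ge2$ a $j$-block has $b^d$ children. A $1$-block is a box with sides in $[b,b^2]$. So every block has at most $D$ children.

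A *$0$-seed* is a point. A *$j$-seed* is a union of two $(j-1)$-seeds lying in different children of one $j$-block. It has $2^j$ points. By induction, a $j$-block contains at most $D^{2\cdot2^j-2}$ such seeds. A set is *thin* if it has at most $2^j$ points in every $j$-block, for all $j$. Seeds are thin.

A $j$-block is *$B$-bad* if it contains a $j$-seed included in the set $B$. A block that is not $B$-bad has at most one $B$-bad child. Let $\mathcal I$ be the set of irregular vertices.

- A block is *live* if neither it nor any ancestor is $\mathcal I$-bad. The set of live vertices is $\Lambda^*$.
- A block is *$B$-clear* if it is live and neither it nor any ancestor is $B$-bad.

A clear block has at most two children that are not clear. Given $B$, let $\mathcal D(f)$ be the sum of $(f(x)-f(y))^2$ over edges with both ends clear.

**Lemma 4.** *If $\Lambda$ is clear, there is a probability measure $\mu$ on the clear vertices such that, for every $f$ and every thin set $S$ of clear vertices,*
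$$\sum_{x\in S}(f(x)-\mu f)^2\le C_0\,\mathcal D(f),\qquad C_0=C_0(d).$$

*Proof.* Take a box with sides at least $b$ and delete at most two vertices. Extend a function to each deleted vertex by copying its value at a remaining neighbour. Two remaining vertices at graph distance at most $3$ lie in a sub-box of side $4$. This sub-box is $3$-connected, so they are joined by a bounded path of remaining vertices. Hence the extension multiplies the Dirichlet energy by at most a constant $C_d$.

The same holds for two such boxes sharing a face. At most four edges across the face touch a deleted vertex, and each can be bypassed through a nearby unaffected edge. For two cubes of side $b$, the Poincaré inequality now bounds the squared difference of the averages over their remaining vertices by $C_db^{2-d}$ times the energy on the remaining vertices.

Put $f_{\{x\}}=f(x)$. For a larger clear block $Q$, let $f_Q$ be the average of $f_{Q'}$ over its clear children $Q'$. Write $\mathcal D_X$ for the part of $\mathcal D$ inside $X$. We claim that adjacent clear $j$-blocks satisfy
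$$(f_Q-f_{Q'})^2\le C4^{-j}\mathcal D_{Q\cup Q'}(f).$$
For $j\le1$ this follows from connectivity. For $j\ge2$, apply the preceding paragraph to the children and use induction. Each edge is counted at most $2d$ times, so it suffices that $2dC_db^{2-d}\le1/4$. This holds for large $b$, since $d\ge3$.

The clear children of a clear $j$-block $Q$ form a connected graph of bounded size. So each of them satisfies $(f_{Q'}-f_Q)^2\le C4^{-j}\mathcal D_Q(f)$. Set $\mu f=f_\Lambda$. Telescoping over ancestors and using thinness gives
$$\|f-\mu f\|_{\ell^2(S)}\le\sum_j\big(C2^j4^{-j}\mathcal D(f)\big)^{1/2}.\qquad\square$$

**Lemma 5.** *A path of edges of diameter at least $b^{r+1}$ that meets only clear $r$-blocks contains an $r$-seed of clear vertices.*

*Proof.* We show by induction that diameter $\lfloor s_r\rfloor-1$, measured in $\mathbb Z^d$, suffices. The case $r=0$ is trivial. Take a subpath of exactly this diameter. It meets at most $2^d$ $r$-blocks, which have at most $2^{d+1}$ non-clear children in total.

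In some coordinate the subpath crosses at least $b-3$ complete $(r-1)$-intervals. Discard the intervals onto which one of those non-clear children projects. In the slab over each remaining interval, induction gives a clear $(r-1)$-seed on the subpath. For large $b$ there are more than $2^d$ of these, so two lie in the same $r$-block. $\square$

## 3. Pins

Let $A\subset\Lambda^*$ be nonempty, and call its elements *pins*. Cut the loops at every visit to $A$. The resulting paths from $A$ to $A$ are the *$A$-strands*. They depend only on $(\pi_x)_{x\notin A}$. For disjoint $A,S$, let $k(A,S)$ be the number of $(A\cup S)$-strands from $A$ to $S$. Since in- and out-degrees agree, $k(A,S)=k(S,A)$.

An $\{x\}$-strand is an *excursion* from $x$. Given $(\pi_y)_{y\ne x}$, the permutation of the $n_x$ excursions induced by $\pi_x$ has the Ewens$(\theta)$ law.

Let $\mathbb Q_A(\pi)\propto\theta^{\#\{\text{loops avoiding }A\}}$. Under $\mathbb Q_A$, the $\pi_x$ with $x\in A$ are uniform, independent of each other, and independent of the rest.

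**Lemma 6.** *Every event $F$, possibly involving additional independent randomness, satisfies $\mathbb P(F)\le M^{C|A|}\,\mathbb Q_A(F)^{1/2}$.*

*Proof.* Let $c_A$ be the number of loops meeting $A$, and let $y=\max(\theta,1/\theta)^2$. Given the strands, reveal the wirings at $A$ one in-link at a time. At each step at most one available choice closes a loop. Hence
$$\mathbb Q_A[y^{c_A}]\le\prod_{x\in A}\prod_{i=1}^{n_x}\Big(1+\frac yi\Big)\le\prod_{x\in A}(n_x+1)^y.$$
Now $\mathbb P(F)=\mathbb Q_A[\theta^{c_A}\mathbf 1_F]/\mathbb Q_A[\theta^{c_A}]$. Apply Cauchy–Schwarz to the numerator, and use $1/\mathbb Q_A[\theta^{c_A}]\le\mathbb Q_A[\theta^{-c_A}]$. $\square$

**Lemma 7.** *Let $H$ be a finite directed multigraph with equal in- and out-degree at each vertex outside $A$. Wire these vertices uniformly, conditioned on the event (assumed possible) that no loop avoids $A$.*

*(a) The strand starting with a link $e$ ends at a vertex distributed as the first point of $A$ visited by simple random walk on $H$ from $e^+$.*

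*(b) Partition $A$ into classes $S_i$, and let $h_i(x)$ be the probability that this walk from $x$ first visits $A$ in $S_i$. The expected number of strands joining different classes is*
$$\tfrac12\sum_i\mathcal E_H(h_i),\qquad\text{where }\ \mathcal E_H(h)=\sum_{e\in H}\big(h(e^-)-h(e^+)\big)^2.$$

*Proof.* (a) Fix an order of the out-links of $A$ with $e$ last, and traverse the strands in this order. At each $x\notin A$, record the order in which its out-links are used. The last-used links form a forest directed towards $A$, since last-exit times increase along them.

Conversely, take any orders whose last links form such a forest, and run the walkers accordingly. They stop only in $A$, so they use all in-links of $A$. If $x\notin A$ had an unused out-link, its forest link would be unused. The head of that link would then have an unused out-link, and so on until we reach an unused in-link of $A$. This is impossible.

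So admissible wirings correspond bijectively to such orders, and the forest is uniform. The strand of $e$ is traversed last, so it contains the forest link of each of its interior vertices. It therefore ends at the root of $e^+$. By Wilson's algorithm [W], this root has the stated law.

(b) With $h=(h_i)_i$ we have
$$\sum_i\mathcal E_H(h_i)=\sum_e\big(|h(e^+)|^2-|h(e^-)|^2\big)+2\sum_eh(e^-)\cdot\big(h(e^-)-h(e^+)\big).$$
The first sum vanishes, because degrees agree outside $A$ and $|h|=1$ on $A$. In the second sum, tails outside $A$ contribute zero by harmonicity. A link with tail in $S_i$ contributes $1-h_i(e^+)$. Now use (a). $\square$

Under $\mathbb Q_A$, reveal the loops avoiding $A$ and then some strands, one after another. The unrevealed links are then wired exactly as in Lemma 7. This remains true after revealing an initial segment of a strand, if that segment is regarded as a single link.

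We also need a counting bound. Colour a fraction $p$ of the in-links and the same fraction of the out-links at $x$ red, and the others blue. A uniform $\pi_x$ preserves colours with probability
$$\binom{n_x}{pn_x}^{-1}\le(n_x+1)\,p^{pn_x}(1-p)^{(1-p)n_x}.\tag{1}$$

## 4. Two thin sets are joined by many strands

Fix the link configuration. Let $n=2^{j_0}$ be the power of two in $[2J,4J)$.

**Proposition 8.** *There are constants $\kappa,c>0$ such that, for all disjoint thin sets $S_1,S_2\subset\Lambda^*$ of size $n$,*
$$\mathbb P\big(k(S_1,S_2)\le\kappa Mn\big)\le e^{-cMn}.$$

*Proof.* Put $\eta=\gamma^2/16$. To *probe* a pin set $A$, order its out-links uniformly at random, independently of $\pi$. Call the first $\lfloor\eta\sum_{x\in A}n_x\rfloor$ of them *probes*. Let $H(A)$ be the union of the $A$-strands that do not start with a probe. Let $B(A)$ be the set of $x\in\Lambda^*\setminus A$ with at least $\gamma n_x$ in-links outside $H(A)$.

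A live vertex outside $A\cup B(A)$ has fewer than $M/4$ in-links and fewer than $M/4$ out-links outside $H(A)$. So every edge at it carries at least $M/2$ links of $H(A)$.

**Step 1: a set reached by many strands is unlikely to lie in $B(A)$.** Let $S\subset\Lambda^*\setminus A$. Fix the wirings outside $A\cup S$, let those at $S$ be uniform, and put $k=k(A,S)$. We claim that
$$\Pr\big(S\subset B(A)\big)\le M^{C|S|}e^{-\gamma k/2}.\tag{2}$$

Colour an $(A\cup S)$-strand red if it lies in $H(A)$, and blue otherwise. Fix the probes, and suppose that $j$ of the $k$ strands from $A$ to $S$ start with one. Then exactly $j$ of the $k$ strands from $S$ to $A$ are blue. There are $\binom kj$ choices for these.

Next fix the red fractions $p_x\le1-\gamma$ for $x\in S$. There are at most $M^{C|S|}$ choices. Up to a factor $M^{C|S|}$, the bound (1) is a product over the strands ending at points $x\in S$. A red strand has factor $p_x$ and a blue one has factor $1-p_x$. Sum over the colours. Each strand from $S$ to $S$ contributes $1$, and the strands from $A$ to $S$ contribute at most $(1-\gamma)^{k-j}$.

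The value $j$ has probability at most $\binom kj\eta^j$. So (2) follows from
$$\sum_j\binom kj^2\eta^j(1-\gamma)^{k-j}\le\big(\sqrt\eta+\sqrt{1-\gamma}\big)^{2k}\le e^{-\gamma k/2}.$$

**Step 2: adding pins.** We construct disjoint classes $S_3,S_4,\dots$, and write $A_i=S_1\cup\dots\cup S_i$. At stage $i\ge2$, probe $A_i$ with fresh randomness. Call a pin *blocked* if it is not $B(A_i)$-clear. If fewer than $|A_i|/4$ pins are blocked, stop.

Otherwise choose a blocked pin uniformly. Its smallest $B(A_i)$-bad ancestor is a $j$-block with $j\ge1$. Let $S_{i+1}\subset B(A_i)$ be a $\lceil\log_2j\rceil$-seed in that block, chosen by a fixed rule. Then $j\le|S_{i+1}|\le2J\le n$. The process stops, because $A_i$ grows.

Given $\pi$ and the probes, a set $S$ is chosen with probability at most $\omega(A_i,S)\mathbf 1\{S\subset B(A_i)\}$, where
$$\omega(A,S)=\frac4{|A|}\sum_{x\in A}\sum_{j=1}^J\mathbf 1\{S\text{ is a }\lceil\log_2j\rceil\text{-seed in the }j\text{-block of }x\}.$$
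These weights do not depend on $\pi$, and
$$\sum_{|S|=q}\omega(A,S)\le4\sum_{j\le q}D^jD^{2q}\le D^{4q}.\tag{3}$$

Fix a possible final sequence $\mathbf S=(S_1,\dots,S_t)$ and put $A=A_t$. Probe $A_2,\dots,A_t$ independently. Let $F_{\mathbf S}$ be the event that

- $k(S_1,S_2)\le\kappa Mn$;
- $S_i\subset B(A_{i-1})$ for $3\le i\le t$;
- fewer than $|A|/4$ pins are blocked at stage $t$.

Then
$$\mathbb P\big(k(S_1,S_2)\le\kappa Mn\big)\le\sum_{\mathbf S}\mathbb P(F_{\mathbf S})\prod_{i=3}^t\omega(A_{i-1},S_i).\tag{4}$$
We will show that $\mathbb Q_A(F_{\mathbf S})\le e^{-cM|A|}$. By Lemma 6 and (3), the right side of (4) is then at most
$$\sum_{m\ge0}(2D^4)^m\big(M^Ce^{-cM/2}\big)^{2n+m},$$
which proves the proposition for large $M$.

**Step 3: few strands join different classes.** Put $k_i=k(A_{i-1},S_i)$, and for $i\ge3$ put
$$Y_i=e^{\gamma k_i/2}\mathbf 1\{S_i\subset B(A_{i-1})\}.$$
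Under $\mathbb Q_A$, condition on the wirings outside $A_i$ and on the probes of $A_i,\dots,A_t$. This determines $k_i$ and $Y_{i+1},\dots,Y_t$. By (2), $Y_i$ has conditional mean at most $M^{C|S_i|}$. Hence $\mathbb Q_A[\prod_iY_i]\le M^{C|A|}$, and
$$\mathbb Q_A\Big(F_{\mathbf S},\ \sum_{i\ge3}k_i>\kappa M|A|\Big)\le M^{C|A|}e^{-\gamma\kappa M|A|/2}.$$

Call an $A$-strand *crossing* if it joins different classes, and let $\Phi$ be the number of crossing strands. A strand joining $S_i$ and an earlier class, in either direction, is also an $A_i$-strand. So $\Phi\le2\sum_{i\ge2}k_i$. It remains to bound the probability of
$$F'=F_{\mathbf S}\cap\{\Phi\le3\kappa M|A|\}.$$

**Step 4: the last probes should find many crossing strands.** Reveal the loops avoiding $A$. Then reveal the $T\ge\eta M|A|/2$ probes of $A$ and their strands, one at a time. Just before step $s$, let $H$ be the set of unrevealed links, and let $q_s$ be the conditional probability that the next strand is crossing. The next probe is uniform among the unrevealed out-links of $A$. So Lemma 7 gives
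$$q_s\ge\frac1{2\Gamma M|A|}\sum_i\mathcal E_H(h_i).$$

Suppose that $F'$ occurs, and use Lemma 4 with $B=B(A)$. Since $H\supset H(A)$, the functions $h_i$ are defined at all clear vertices and sum to $1$. So $\mu h_i\le1/2$ for all but at most one $i$. The other classes contain at least $3|A|/4-n\ge|A|/4$ clear pins. Every class is thin, and $h_i=1$ on $S_i$. Therefore
$$\sum_i\mathcal D(h_i)\ge\frac{|A|}{16C_0}.$$

An edge between two clear vertices, not both pins, carries at least $M/2$ links of $H$. An edge between pins of the same class contributes nothing to this sum. An edge between pins of different classes contributes $2$, and it carries at least $M$ crossing strands. Thus
$$\sum_i\mathcal D(h_i)\le\frac2M\sum_i\mathcal E_H(h_i)+6\kappa|A|.$$
For $\kappa\le1/(192C_0)$ we conclude that, on $F'$, every $q_s$ is at least $c_0:=1/(128C_0\Gamma)$.

Let $X_s$ be the indicator that the $s$-th strand is crossing. The process $\exp\sum_{s\le j}(q_s/2-X_s)$ is a supermartingale, so
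$$\mathbb Q_A(F')\le\exp\big(3\kappa M|A|-c_0\eta M|A|/4\big).$$
Taking $\kappa$ small completes the proof. $\square$

## 5. Unions of loops are evenly spread

For a set $\mathcal U$ of links, let $\rho_{\mathcal U}(x)$ be the fraction of the in-links at $x$ that lie in $\mathcal U$. A *break* of $\mathcal U$ is a link $e$ such that exactly one of $e,\pi e$ lies in $\mathcal U$. An *arc* is a set of consecutive links of a loop, possibly the whole loop. Removing an arc adds at most two breaks.

Let $\delta\in(0,\gamma/2]$ be a constant depending only on $\theta$ and $\Gamma$. It is fixed in the proof of Lemma 11.

**Proposition 9.** *Let $S_1,S_2$ be as in Proposition 8. With $\mathbb P$-probability at least $1-e^{-cMn}$, no set $\mathcal U$ with at most $3n$ breaks satisfies $\min_{S_2}\rho_{\mathcal U}\ge\max_{S_1}\rho_{\mathcal U}+\delta$.*

*Proof.* Put $A=S_1\cup S_2$. By Proposition 8 and Lemma 6, it suffices to work under $\mathbb Q_A$, given strands with $k(S_1,S_2)>\kappa Mn$.

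Suppose that such a set $\mathcal U$ exists. For each in-link $e$ of $A$, colour the head of $e$ and the tail of $\pi e$ red if $e\in\mathcal U$, and blue otherwise. The wirings at $A$ preserve these colours. All but at most $3n$ exceptional strands have the same colour at both ends.

Fix the exceptional strands and the fractions $p_x=\rho_{\mathcal U}(x)$ for $x\in A$. There are at most $M^{Cn}$ choices. Write (1) as a product over the $2n_x$ strand ends at $x$, with factor $\sqrt{p_x}$ for red and $\sqrt{1-p_x}$ for blue. Now sum over the colours. An exceptional strand contributes at most $1$. Any other strand from $x$ to $y$ contributes
$$\sqrt{p_xp_y}+\sqrt{(1-p_x)(1-p_y)}\le e^{-(p_x-p_y)^2/2}.$$
The total is at most $M^{Cn}\exp(-\delta^2(\kappa M-3)n/2)$. $\square$

Given $\mathcal U$ and a number $a$, call a seed in $\Lambda^*$ *weak* if $\rho_{\mathcal U\setminus\alpha}\le a$ on the whole seed for some arc $\alpha$, possibly empty, of length less than $\sqrt L$.

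**Lemma 10.** *The following event $\mathcal G$ has $P$-probability $1-o(1)$.*

*(G1) $|\Lambda^*|\ge V/2$.*

*(G2) At most $V/M$ live vertices have fewer than $\kappa M$ excursions of length at least $\sqrt L$.*

*(G3) Whenever $\mathcal U$ has at most $J$ breaks and $\rho_{\mathcal U}\ge a+\delta$ at $V/M$ or more live vertices, then for every $j$ at most $2^{-j}V/M$ vertices lie in $j$-blocks containing a weak $j$-seed.*

*Proof.* Put $\varepsilon_j=(D/M)^{2^{j+1}}$. By (H), any $k$ given $j$-blocks are all $\mathcal I$-bad with probability at most $\varepsilon_j^k$. In particular,
$$P(\text{a given }r\text{-block is not live})\le2\varepsilon_r.\tag{5}$$
For fixed $j$, a union bound shows that with probability $1-o(1)$ at most a fraction $3\varepsilon_j$ of the $j$-blocks are $\mathcal I$-bad. Blocks of one level have volumes within a factor $2^d$. Use this for $j<r$, use (5) and Markov's inequality for the higher levels, and let $r\to\infty$. This gives (G1).

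Now fix the links. Independently of $\pi$, draw two independent samples, each of $\lceil2Mn\rceil$ uniform vertices. For $j<j_0$, a *$j$-candidate* is a union of $n2^{-j}$ live $j$-seeds, taken in the $j$-blocks of distinct points of one sample. A *$j_0$-candidate* is any live $j_0$-seed. Since $V\le D^n$, there are at most $M^{Cn}$ candidates in all. By a union bound, with probability $1-o(1)$,
$$\begin{gathered}\text{every pair of disjoint thin candidates of size }n\text{ satisfies}\\ k(S_1,S_2)>\kappa Mn\text{ and the conclusion of Proposition 9.}\end{gathered}\tag{6}$$

Fix a wiring for which (G3) fails, with $\mathcal U,a,j$. If $j\ge j_0$, there is a weak $j_0$-seed $S_1$. If $j<j_0$, then with probability at least $1/2$ the first sample provides a $j$-candidate $S_1$ made of weak seeds. Independently, with probability at least $1/2$ the second sample provides a $0$-candidate $S_2$ on which $\rho_{\mathcal U}\ge a+\delta$.

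With probability $1-o(1)$, the sample points are more than $2\sqrt L$ from each other, and from $S_1$ when $j\ge j_0$. A $j_0$-block has diameter at most $(\log L)^C$. So $S_1$ and $S_2$ are then thin and more than $\sqrt L$ apart.

Remove from $\mathcal U$ the at most $n$ arcs that witness weakness of the seeds of $S_1$. We may assume that each of these arcs meets $S_1$, so none meets $S_2$. The resulting set has at most $J+2n\le3n$ breaks, and it violates (6). Thus failure of (G3) makes (6) fail with conditional probability at least $1/4-o(1)$. This proves (G3).

If (G2) fails, choose $0$-candidates $S_1,S_2$ among the offending vertices in the same way. Each strand from $x\in S_1$ to $S_2$ begins a distinct excursion from $x$ of length at least $\sqrt L$. So $k(S_1,S_2)\le\kappa Mn$, which again violates (6). $\square$

## 6. Macroscopic loops and short loops

Let $\bar\rho(\mathcal U)$ and $\operatorname{Var}\rho_{\mathcal U}$ be the mean and variance of $\rho_{\mathcal U}(x)$ for $x$ uniform in $\Lambda^*$. Then $\bar\rho$ is a probability measure on links that does not depend on $\pi$. On $\mathcal G$,
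$$\bar\rho(\mathcal U)\le\frac{2|\mathcal U|}{MV}.\tag{7}$$

**Lemma 11.** *Let $\mathcal A_K$ be the event that there are at most $K$ loops, each of $\bar\rho$-mass at least $\gamma/(8K)$, whose total mass is at least $1-\gamma/4$. Then $\lim_{K\to\infty}\liminf_LP(\mathcal A_K)=1$.*

*Proof.* On $\mathcal G$, let $\mathcal U$ be a union of loops. Apply (G3) with $j=0$ to $\mathcal U$ and to its complement. It shows that $\rho_{\mathcal U}$ is within $\delta$ of its median at all but $2V/M$ live vertices. Hence $\operatorname{Var}\rho_{\mathcal U}\le2\delta^2$. Averaging over a uniformly random union of loops gives
$$\sum_{\text{loops }\ell}\operatorname{Var}\rho_\ell\le8\delta^2.$$
Outside $\mathcal G$ this sum is at most $1$.

Let $F_K$ be the event that no union of at most $K$ loops has mass at least $1-\gamma/8$. Choose $x\in\Lambda^*$ uniformly and resample $\pi_x$ from its conditional law. This affects at most $\Delta$ loops, so it maps $F_{K+\Delta}$ into $F_K$.

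An Ewens permutation has a cycle containing a fraction at least $1-\gamma/16$ of its points with probability bounded below uniformly in its size. On $F_K$, the corresponding loop has $\rho_\ell(x)-\bar\rho(\ell)\ge\gamma/16$. So, for some $c_*=c_*(\theta,\Gamma)>0$,
$$c_*P(F_{K+\Delta})\le E\Big[\mathbf 1_{F_K}\sum_\ell\operatorname{Var}\rho_\ell\Big]+o(1)\le8\delta^2P(F_K)+o(1).$$
Fix $\delta$ with $16\delta^2\le c_*$. Then $\limsup_LP(F_K)\to0$ as $K\to\infty$. Outside $F_K$, discarding the loops of mass below $\gamma/(8K)$ gives $\mathcal A_K$. $\square$

Together with (7), Lemma 11 proves **part (i)** of Theorem 3.

Next let $k_x$ be the number of excursions from $x$ of length at least $\sqrt L$. Under the Ewens law, any other excursion lies in a cycle containing none of these with probability $\theta/(\theta+k_x)$. By (G2), (5), (H) and Cauchy–Schwarz,
$$\frac1VE\sum_i\ell_i\mathbf 1\{\ell_i<\sqrt L\}\le\frac1V\sum_xE\frac{\theta n_x}{\theta+k_x}\le\frac{\theta\Gamma}\kappa+\Gamma+\Gamma M\sqrt{2\varepsilon_0}+o(1).$$
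Since $\varepsilon_0=(D/M)^2$, the bound does not depend on $M$. This proves **part (ii)** for one cutoff. The general case follows from (iii) and uniform integrability.

We record some notation for the next two proofs. Let $\mathcal G_r$ be the event that $\mathcal G$ holds and at most $2^{-r}V$ vertices lie in non-live $r$-blocks. By (5), $\liminf_LP(\mathcal G_r)\to1$ as $r\to\infty$. Write $w=b^{r+1}$. Passing to the $w$-neighbourhood multiplies the volume of a union of $r$-blocks by at most $C$.

Call $x$ *$(w,R)$-crowded* if more than $R$ links have their head within distance $w$ of $x$. By (H), the expected fraction of crowded vertices tends to $0$ as $R\to\infty$, uniformly in $L$.

A *contact* is an ordered pair of links, possibly equal, with the same live head. Each link is in contact with at most $\Delta$ links.

**Lemma 12.** *For every $\zeta>0$ there is $R$ such that, for large $L$, the following holds with probability at least $1-\zeta$. Let $\mathcal U$ be any set with at most $J$ breaks and $\bar\rho(\mathcal U)\ge1/4$. Then, for all but $\zeta V$ links $e$ on loops longer than $R$, one of $e,\pi e,\dots,\pi^Re$ is in contact with a link of $\mathcal U$.*

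*Proof.* Work on $\mathcal G_r$. We have $\rho_{\mathcal U}\ge\delta$ on at least $V/16$ live vertices, so (G3) applies with $a=0$.

Let $X$ consist of the $(w,R)$-crowded vertices and of the vertices within distance $w$ of the boundary of the box, of a non-live $r$-block, or of an $r$-block containing a weak $r$-seed. Apart from the crowded ones, $X$ has at most $C2^{-r}V$ vertices.

Let $e$ lie on a loop longer than $R$, with $e^+\notin X$. The loop reaches distance $w$ from $e^+$ within $R$ steps. By Lemma 5 with $B=\emptyset$, this stretch visits all points of a live $r$-seed. That seed is not weak, so $\rho_{\mathcal U}>0$ at one of its points.

At most $(|X|\sum_xn_x^2)^{1/2}$ links have their head in $X$. Choose $r$ and then $R$ large, and use (H) and Markov's inequality. $\square$

## 7. No loops of intermediate length

**Part (iii)** follows from the next proposition.

**Proposition 13.** *For every $\zeta>0$ there are $R'$ and $t>0$ such that, for large $L$, with probability at least $1-\zeta$ the loops with length in $(R',tV]$ contain at most $\zeta V$ links.*

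*Proof.* Let $\mathcal X$ be the set of links $e$ with live tail such that the excursion from $e^-$ starting with $e$ has length at most $tV$ and reaches distance $w=b^{r+1}$ from $e^-$ in fewer than $\sqrt L$ steps. We first show that for every $\zeta>0$ there are $r,t$ with
$$\limsup_LP(|\mathcal X|\ge\zeta V)\le2\zeta.\tag{8}$$

Choose $K$, then $r$, then an integer $q$ large, and finally $t$ small. We may assume that $P(\mathcal A_K\cap\mathcal G_r)\ge1-\zeta$. Put
$$\Omega=\mathcal A_K\cap\mathcal G_r\cap\{|\mathcal X|\ge\zeta V\}.$$
Independently of $\pi$, sample uniform links $e_1,\dots,e_q$ among those with live tail, and uniform live vertices $z_1,\dots,z_q$. Put $x_i=e_i^-$, and let $A$ consist of all the $x_i$ and $z_i$. We will define an event $F$ and bound its probability from both sides.

**Lower bound.** Fix a configuration in $\Omega$. With probability at least $(\zeta/\Delta)^q$, all $e_i$ lie in $\mathcal X$. Condition on this, so that the $e_i$ are independent and uniform in $\mathcal X$. Let $\mathcal U_1$ be the union of the loops given by $\mathcal A_K$, selected by a fixed rule. With conditional probability at least $9/10$, the following three properties hold.

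- The $2q$ pins are at mutual distance at least $\sqrt L$.
- Every loop of $\mathcal U_1$ visits some $z_j$. This uses that $q$ is large.
- No excursion from an $e_i$ visits another pin. This uses that $t$ is small.

Let $\mathcal U_i$ be $\mathcal U_1$ with the first $i-1$ excursions removed. It has at most $2q\le J$ breaks, and $\bar\rho(\mathcal U_i)\ge1-\gamma/3$ by (7). So $\rho_{\mathcal U_i}\ge1-\gamma/2$ on at least a third of $\Lambda^*$, and (G3) applies to $\mathcal U_i$ with $a=1-\gamma$.

Call a block *sound at step $i$* if it is live and no $j$-block containing it contains a weak $j$-seed, for any $j$. Call step $i$ *safe* if

- $x_i$ is farther than $w$ from the boundary of the box;
- all $r$-blocks within distance $w$ of $x_i$ are sound;
- at least $q/2$ of the $z_j$ are sound.

The set $\mathcal U_i$ is independent of $e_i$ and of the $z_j$. So step $i$ is unsafe with probability at most $C\Delta2^{-r}/\zeta+8/M\le1/10$. By Markov's inequality, at least $q/2$ steps are safe with probability at least $4/5$.

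Let $F$ be the event that $\Omega$ holds, all $e_i$ lie in $\mathcal X$, the three properties hold, and at least $q/2$ steps are safe. We have shown that
$$P(F)\ge\tfrac12(\zeta/\Delta)^qP(\Omega).\tag{9}$$

**Upper bound.** Fix the links and the samples. Under $\mathbb Q_A$, reveal the loops avoiding $A$, and then the strands from $e_1,e_2,\dots$ in order. Pause the $i$-th strand when it first reaches a vertex $y$ at distance $w$ from $x_i$. Let $\alpha$ be its revealed part, and let $H$ be the remaining graph, with $\alpha$ regarded as one link.

By Lemma 7, the strand ends at $x_i$ with conditional probability $h(y)$, where $h$ is the probability that the walk on $H$ first visits $A$ at $x_i$. We claim that on $F$, at every safe step,
$$h(y)\le p:=C\big(2^{-r/2}+q^{-1/2}\big).$$

On $F$ we have $H\supset\mathcal U_i\setminus\alpha$. Let $B$ be the set of live vertices where $\rho_{\mathcal U_i\setminus\alpha}\le1-\gamma$. Sound blocks are $B$-clear. No two pins are adjacent, so every edge between clear vertices carries at least $M/2$ links of $H$. Lemma 7(b), with classes $\{x_i\}$ and $A\setminus\{x_i\}$, gives $\mathcal E_H(h)\le2\Delta$. Hence $\mathcal D(h)\le C$.

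The sound $z_j$ form a thin set on which $h=0$. So Lemma 4 gives $\mu h\le Cq^{-1/2}$. If $h(y)>0$, the maximum principle gives a directed path in $H$ from $y$ to $x_i$ along which $h\ge h(y)$. By Lemma 5, its final part within distance $w$ of $x_i$ contains a clear $r$-seed. Lemma 4 applied to this seed gives $h(y)\le\mu h+C2^{-r/2}$. This proves the claim.

The inequality $h(y)\le p$ is determined by what has been revealed at the pause. A union bound over the set of steps at which it holds gives $\mathbb Q_A(F)\le2^qp^{q/2}$. By Lemma 6 and (9),
$$P(\Omega)\le2\big(M^Cp^{1/4}\Delta/\zeta\big)^q\le\zeta$$
for large $r$ and $q$. This proves (8).

**Conclusion.** Take $R$ from Lemma 12, applied with $\mathcal U=\mathsf E$. Take $r,t$ from (8), with $\zeta$ replaced by $\zeta'=\zeta/((R+1)\Delta)$. Choose $R'\ge R$ so that, with probability at least $1-\zeta$, at most $\zeta'V$ vertices are $(w,R')$-crowded.

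A live vertex on a loop with length in $(R',tV]$ is either crowded or the tail of a link of $\mathcal X$. So with probability at least $1-5\zeta$, these loops contain at most $\zeta V+2(R+1)\Delta\zeta'V=3\zeta V$ links. Since $\zeta$ is arbitrary, the proposition follows. $\square$

## 8. The Poisson–Dirichlet law

For sets of links, put $\|\alpha\|=|\alpha|/V$ and
$$W(\alpha,\alpha')=V^{-1}\#\{\text{contacts in }\alpha\times\alpha'\}.$$
For a contact $(e,f)$ with $e\ne f$, let $\pi^{ef}$ be the wiring obtained by exchanging $\pi e$ and $\pi f$. This involution merges two loops or splits one, so it changes the probability by a factor $\theta^{\pm1}$.

**Proposition 14.** *There are random $\lambda_L$, with $\lambda_L$ and $1/\lambda_L$ tight, such that*
$$\sup_{\alpha,\alpha'\text{ disjoint arcs}}\big|W(\alpha,\alpha')-\lambda_L\|\alpha\|\|\alpha'\|\big|\to0\quad\text{in probability.}$$

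*Proof.* Let $\mathcal M_t$ be the union of the loops longer than $tV$. By Lemma 11 and (7), the event
$$\mathcal G\cap\{\bar\rho(\mathcal M_t)\ge3/4\}\tag{10}$$
has limiting probability as close to $1$ as we wish when $t$ is small. For an arc $\alpha$ define
$$\operatorname{disc}(\alpha)=\min_{0\le\lambda\le\Delta}\ \max_{\alpha'}\big|W(\alpha,\alpha')-\lambda\|\alpha'\|\big|,$$
where $\alpha'$ ranges over the arcs disjoint from $\alpha$.

**Step 1: a square function estimate.** Fix $s\in(0,1]$. Let $z$ be a uniform link, independent of $\pi$, and let $\alpha=\{\pi^iz:0\le i<\lfloor sV\rfloor\}$. Let $g(e)\in[0,\Delta]$ be the number of links of $\alpha$ in contact with $e$. For $T$ a power of two, put
$$\phi_T(e)=\frac1T\sum_{i=1}^Tg(\pi^ie),\qquad\psi_T(e)=\phi_T(e)-\phi_T(\pi^{-T}e).$$
Composition with $\pi$ is unitary. On its eigenspace with eigenvalue $\xi$, the map $g\mapsto\psi_T$ has norm at most $\min\big(T|1-\xi|,\,4/(T|1-\xi|)\big)$. Hence
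$$\sum_T\sum_e\psi_T(e)^2\le C\sum_eg(e)^2\le C\Delta^3V.\tag{11}$$

Let $\Xi_T$ be the sum of $(\phi_T(e)-\phi_T(f))^2$ over the contacts with $e,f\notin\alpha$ and both links on loops longer than $T$. We claim that
$$\sum_TE\,\Xi_T\le C\Delta^4V.\tag{12}$$

If $f=\pi^ie$ with $|i|\le T$, the term is at most $(\Delta i/T)^2$. For each contact, these terms sum over $T$ to at most $2\Delta^2$. There are at most $\Delta^2V$ contacts.

Otherwise, pass to $\pi^{ef}$. This changes neither $\alpha$, nor $g$, nor the $T$ links ending with $e$. The $T$ links after $e$ become those that followed $f$. Therefore
$$\phi_T(f)-\phi_T(e)=\psi_T(e;\pi^{ef})-\psi_T(e;\pi).$$
Square this, change variables by the involution, and use (11). This proves (12).

**Step 2: $\operatorname{disc}(\alpha)\to0$ in probability.** Fix $\zeta>0$. Choose $t\le\zeta$ so that (10) has probability at least $1-\zeta$, and take $R$ from Lemma 12. By (12) there are $t'>0$, independent of $L$, and a deterministic $T\in[t'V,tV]$ with $E\,\Xi_T\le\zeta^4V/(R+1)$. All the statements in the rest of this step hold together with probability at least $1-4\zeta$.

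Put $\mathcal M=\mathcal M_t\setminus\alpha$. By (7), $\bar\rho(\mathcal M)\ge1/2$. At most $\zeta V/(R+1)$ contacts within $\mathcal M$ have $|\phi_T(e)-\phi_T(f)|>\zeta$.

The function $\phi_T$ changes by at most $\Delta/T$ per step along a loop. So $\mathcal M$ can be cut into arcs on each of which $\phi_T$ varies by at most $\zeta$. Their number is tight, hence less than $J/2$.

Let $\lambda$ be a $\bar\rho$-median of $\phi_T$ on $\mathcal M$. Let $\mathcal U_-$ be the union of those arcs on which $\phi_T\le\lambda$ somewhere. Define $\mathcal U_+$ in the same way with $\phi_T\ge\lambda$. Lemma 12 applies to both sets.

So all but $4\zeta V$ links $e\in\mathcal M$ are followed, within $R$ steps inside $\mathcal M$, by a contact with $\mathcal U_-$ and a contact with $\mathcal U_+$, across each of which $\phi_T$ changes by at most $\zeta$. For these links, $|\phi_T(e)-\lambda|\le3\zeta$.

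The sums of $g$ and of $\phi_T$ over an arc differ by at most $\Delta T$. An arc disjoint from $\alpha$ either lies in $\mathcal M$ or has length at most $tV$. Hence
$$\operatorname{disc}(\alpha)\le3\zeta|\mathsf E|/V+5\Delta\zeta.$$

**Step 3: all arcs at once.** If two arcs differ by at most $\zeta V$ links, then $\operatorname{disc}(\alpha_1)\le2\operatorname{disc}(\alpha_2)+2\Delta\zeta$. Every arc with length between $2\zeta V$ and $V$ differs by at most $4\zeta V$ links from the arc of Step 1, for some $s\in\zeta\mathbb N\cap(0,1]$ and at least $\zeta V$ choices of $z$. Shorter arcs have $\operatorname{disc}\le2\Delta\zeta$. So Step 2 gives
$$\max_{|\alpha|\le V}\operatorname{disc}(\alpha)\to0\quad\text{in probability.}$$

Let $\lambda(\alpha)$ be a minimiser in the definition of $\operatorname{disc}(\alpha)$. By the symmetry of $W$, disjoint arcs of length at most $V$ satisfy, uniformly,
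$$\lambda(\alpha)\|\alpha'\|=\lambda(\alpha')\|\alpha\|+o(1).$$

On the event (10), cut $\mathcal M_t$ into arcs with lengths in $[tV/3,tV]$, and fix one of them, $\alpha_0$. We have $|\mathcal M_t|\ge MV/3>10V$. So for any arc $\alpha$ of length at most $V$, one of these arcs is disjoint from both $\alpha$ and $\alpha_0$. Comparing both with it gives
$$\lambda(\alpha)=\|\alpha\|\,\lambda(\alpha_0)/\|\alpha_0\|+o(1).$$
Longer arcs are unions of a tight number of arcs of length at most $V$. This proves the convergence, with $\lambda_L\ge0$ chosen to minimise the supremum in the statement.

**Step 4: tightness.** We have $\lambda_L\le3\Delta/t+o(1)$ on (10). For the lower bound, apply Lemma 12 to $\mathcal U=\mathcal M_t\setminus\alpha_0$ with $\zeta\le t/12$. It gives $W(\alpha_0,\mathcal U)\ge\|\alpha_0\|/(2R+2)$. Since $\mathcal U$ is a union of a tight number of arcs, $\lambda_L\ge V/((2R+2)|\mathsf E|)-o(1)$. $\square$

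**Proof of part (iv).** Pass to a subsequence along which $\lambda_L$ and $(\ell_i/V)_i$ converge jointly in law, to $\lambda>0$ and $X=(X_i)_i$. By Proposition 13, $\Sigma_L/V$ converges jointly to $\Sigma=\sum_iX_i$. We have $\Sigma\ge M/3$ and $E\Sigma^2<\infty$.

For a contact with $e\ne f$, exactly one of $\pi,\pi^{ef}$ has $e$ and $f$ on different loops. Call the link sets of these loops $\alpha$ and $\alpha'$. They are disjoint arcs for both wirings. Let $Y$ be the ranked sequence of the other loop lengths, divided by $V$.

Let $F(Y,x,y)\ge0$ be bounded, continuous for the product topology, and zero when $\min(x,y)$ is below some positive number. For $\varepsilon>0$, the quantity
$$\frac{F(Y,\|\alpha\|,\|\alpha'\|)}{\max\{\varepsilon,\ W(\alpha,\alpha')/(\|\alpha\|\|\alpha'\|)\}}$$
is the same for both wirings. So its expected sum over contacts between different loops equals $\theta$ times its expected sum over contacts within a loop.

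Divide this identity by $V$. Both sums are then bounded. By Proposition 14, contacts between disjoint arcs are asymptotically distributed as $\lambda$ times the product of the length measures. Let $L\to\infty$ and then $\varepsilon\to0$. We obtain
$$E\sum_{i\ne j}X_iX_jF(X^{ij},X_i,X_j)=\theta\,E\sum_iX_i^2\int_0^1F\big(X^i,vX_i,(1-v)X_i\big)\,dv,\tag{13}$$
where superscripts denote deleted entries. Both sides define finite measures carried by $\{x,y>0\}$. So (13) holds for all Borel $F\ge0$.

For a Borel set $I$ and positive integers $a_1,\dots,a_k$ with sum $m$, put
$$p(a_1,\dots,a_k)=E\Big[\mathbf 1\{\Sigma\in I\}\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{j=1}^k(X_{i_j}/\Sigma)^{a_j}\Big].$$
On both sides of (13) we have $\Sigma=x+y+\sum_iY_i$. Take
$$F=\mathbf 1\{\Sigma\in I\}\,\Sigma^{-m}x^{a_1-1}y^{a_2-1}\sum_{i_3,\dots,i_k\text{ distinct}}\ \prod_{j\ge3}Y_{i_j}^{a_j}.$$
The beta integral gives
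$$p(a_1,a_2,a_3,\dots)=\theta\,\frac{(a_1-1)!\,(a_2-1)!}{(a_1+a_2-1)!}\,p(a_1+a_2,a_3,\dots).$$
The sum of $p$ over all set partitions of $\{1,\dots,m\}$ is $P(\Sigma\in I)$. Therefore
$$p(a_1,\dots,a_k)=P(\Sigma\in I)\,\frac{\theta^k\prod_j(a_j-1)!}{\theta(\theta+1)\cdots(\theta+m-1)}.$$
This is the Ewens sampling formula, which characterises $\mathrm{PD}(\theta)$ by Kingman's correspondence [Pit, Chapters 2–3]. So $X/\Sigma$ has law $\mathrm{PD}(\theta)$ and is independent of $\Sigma$. This completes the proof of Theorem 3. $\square$

## 9. Application to loop soups

**Proof of Theorem 1.** Label the $m_{xy}$ steps across each edge uniformly at random, and forget the roots and the order of the walks. We obtain directed links and a wiring with weight
$$(N/2)^{\#\text{loops}}\prod_{xy}\frac{\beta^{m_{xy}}}{m_{xy}!}\prod_xU(n_x).$$
Given the links, the wiring has law $\mathbb P$ with $\theta=N/2$. It remains to verify (H) with $\Gamma$ fixed and $M$ large.

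Sum over the two orientations of each loop. The weight $\mathsf w(m)$ of the edge occupation numbers is then a sum over pairings of undirected links at the vertices, with a factor $N$ per loop.

Add two links on $xy$. At $x$ they are either paired together or inserted into an existing pair, in $2n_x+1$ ways in all. The same holds at $y$. The number of loops changes by at most one. With
$$\nu=\max(N,1/N),\qquad v(n)=\beta(2n+1)\frac{U(n+1)}{U(n)},$$
this gives
$$\frac{\mathsf w(m+2\cdot\mathbf 1_{xy})}{\mathsf w(m)}\in\frac{v(n_x)v(n_y)}{(m_{xy}+1)(m_{xy}+2)}\cdot[\nu^{-1},\nu].\tag{14}$$

We claim that there is a scale $M'$ such that
$$v(n)\le M'\ \text{ for }n\ge M',\qquad v(n)\ge\min\{4\sqrt\nu(n+1),\,c'M'\}\ \text{ for }n\le3d\sqrt\nu M'.\tag{15}$$
Here $M'\to\infty$, with $c'\in(0,1)$ fixed, as $\beta\to\infty$ in case (a) and as $u\to0$ in case (b).

- In case (a), $c_1\beta(n+1)^{1-\tau}\le v(n)\le2c_2\beta(n+1)^{1-\tau}$. Take $M'=(2c_2\beta)^{1/\tau}$.
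- In case (b), $v(n)=\beta(2n+1)e^{-un}$. Take $M'=3\beta/u$. The first term of the minimum is a lower bound for $n\le(\log2)/u$, and the second is a lower bound in the remaining range.

Put $M=c'M'/(4\sqrt\nu)$ and $\Gamma=3d\sqrt\nu M'/M$. Call an edge *overfull* if $m_{xy}>3\sqrt\nu M'$. A vertex with no overfull edge has $n_x\le\Gamma M$.

Condition on all occupation numbers except $m_{xy}$, and recall that $n_x,n_y\ge m_{xy}/2$. By (15), the ratio (14) is at most $1/4$ when $m_{xy}\ge2\sqrt\nu M'$. So the edge is overfull with conditional probability at most $C2^{-M}$, and $E\,m_{xy}^2\le9\nu M'^2$. This gives the moment bound in (H).

If no adjacent edge is overfull, the ratio is at least $4$ when $m_{xy}\le2M-2$. In that case $m_{xy}<M$ has conditional probability at most $C2^{-M}$.

Call an edge *defective* if it is overfull, or if $m_{xy}<M$ and no adjacent edge is overfull. This event depends only on the edge and its adjacent edges. Its conditional probability given all other edges is at most $C2^{-M}$. Every irregular vertex is within distance $1$ of a defective edge.

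From $S$ select at least $c|S|$ vertices at mutual distance at least $10$. A union bound over the nearby edges gives
$$P(\text{no vertex of }S\text{ is regular})\le(C2^{-M})^{c|S|}\le M^{-2|S|}.$$
So (H) holds, and Theorem 3 applies. $\square$

**Proof of Corollary 2.** We use Pfister's theorem [Pf]: for all but countably many $\beta$, all translation-invariant Gibbs states of the XY model agree on rotation-invariant continuous local observables. For such $\beta$, the variational principle [Geo, Chapters 15–16] implies that the spatial average of any such observable converges in probability to a constant, under the free or periodic Gibbs measure.

For the XY weight, the numbers $j_{xy}$ of links from $x$ to $y$ are independent Poisson$(\beta/2)$ variables, conditioned to have equal in- and out-degrees. Write this constraint as an integral over angles $\varphi_x$. A bounded function $f$ of the $j_{xy}$ on a finite set $I$ of directed edges then satisfies $Ef=\langle\hat f\rangle_{\mathrm{XY}}$, where
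$$\hat f=\sum_jf(j)\prod_{(x,y)\in I}\frac{e^{-z_{xy}}z_{xy}^{j_{xy}}}{j_{xy}!},\qquad z_{xy}=\frac\beta2e^{i(\varphi_x-\varphi_y)}.$$
The function $\hat f$ is continuous, local and rotation-invariant. Also $\widehat{fg}=\hat f\hat g$ when the supports are disjoint. Computing the first two moments shows that the spatial average of $f$ converges in probability to a constant.

Since $\theta=1$, the $\pi_x$ are independent and uniform given the links. So the same law of large numbers holds for bounded local functions of the loops. By truncation and (H), it holds for the total length, and for the total length of the loops shorter than any fixed number. Proposition 13 now shows that $\Sigma_L/V$ converges in probability to a constant, which is positive by (i). $\square$
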